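\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\usepackage[a4paper, margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}

\title{Ordinary curves of high degree in the complex plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a Sylvester-Gallai theorem for curves of high degree which, unlike the theorem for lines, holds over the complex numbers.
A curve of degree $d$ is \emph{ordinary} for a finite set $S$ if it contains exactly $d(d+3)/2$ points of $S$ and is determined by them.
We show that if $d$ exceeds an absolute constant, then $n$ points of the complex projective plane that are not on a curve of degree $d$ determine at least $(1-o(1))\binom{n}{d}$ ordinary curves, which is best possible.
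This gives the complex form of a conjecture of Wiseman and Wilson for large $d$ and $n$.
The main step shows that ordinary curves are typical: If $S$ has few points on every curve of bounded degree, then all but a fraction $O(1/d^2)$ of its subsets of size $d(d+3)/2$ span an ordinary curve.
\end{abstract}

\section{Introduction}

By the Sylvester-Gallai theorem, a non-collinear finite set in the real plane spans a line through exactly two of its points.
In the complex plane this is false, the nine flexes of a smooth cubic being the best-known counterexample.
Hirzebruch's inequality \cite{Hi} only provides a line with at most three points; see \cite{Co} for recent work on the complex counterexamples.

Fix a degree $d$, and write throughout
\[N=\binom{d+2}{2},\qquad D=N-1=\frac{d(d+3)}{2}.\]
A curve of degree $d$, possibly reducible, is \emph{ordinary} for a set $S$ if it contains exactly $D$ points of $S$ and no other curve of degree $d$ contains these points.
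Wiseman and Wilson \cite{WW} proved that a finite set in the real plane that is not on a conic has an ordinary conic, and they conjectured the same in every degree (see also \cite[Section 7.2]{BMP}).
Shorter proofs for conics were found by Czapli\'nski et al.\ \cite{Cz} and by Boys, Valculescu, and De Zeeuw \cite{BVZ}.
The latter also obtained $\Omega_c(n^4)$ ordinary conics for such a set of $n$ points with at most $cn$ on a line, where $c<1$.

For $d=3$ and $n\ge 250$, Cohen and De Zeeuw \cite{CZ} found a cubic through exactly nine of the points, though not necessarily determined by them, and they expressed doubt about the conjecture in higher degree.
For general $d$ and large $n$, Huicochea \cite{Hu} found $\Omega_d(n^d)$ curves that are determined by the set and contain at most $(3d^2-3d+4)/2$ of its points.
When any $D$ of the points lie on a unique curve of degree $d$, ordinary curves are supplied by \cite{Hu}, and by the work of Lin and Swanepoel \cite{LS} on ordinary hyperplanes.

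All these results concern real points, and they rest on the Sylvester-Gallai theorem or on refinements such as that of Green and Tao \cite{GT}.
The authors of \cite{Cz} asked whether the theorem for conics survives over $\C$.
We know of no published result that gives ordinary curves of degree $d\ge 4$ without a general position hypothesis, over either field.
We show that in high degree the real numbers are not needed.
From now on $\PP^r$ denotes complex projective space.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ such that the following holds for every fixed $d\ge d_0$, as $n\to\infty$.
Let $S\subset\PP^2$ be a set of $n$ points that is not contained in a curve of degree $d$.
\begin{enumerate}
\item[$(a)$] The set $S$ determines at least $(1-o(1))\binom{n}{d}$ ordinary curves of degree $d$. In particular, it determines one if $n\geq n_0(d)$.
\item[$(b)$] If $c<1$ is fixed and no curve of degree $d$ contains more than $cn$ points of $S$, then $S$ determines $\Omega_{c,d}(n^{D})$ ordinary curves of degree $d$.
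\end{enumerate}
\end{theorem}

The bound in $(a)$ is asymptotically exact, and the condition in $(b)$ is necessary; see Section \ref{sec:construction}.
Since a finitely generated field of characteristic zero embeds in $\C$, the theorem holds over every field of characteristic zero.

The heart of the matter is the case in which $S$ is not concentrated on any curve.
There we can say much more than that ordinary curves exist.

\begin{theorem}\label{thm:proportion}
There is an absolute constant $C_0$, and for every $d$ there is an integer $E$, with the following property.
If a set $S\subset\PP^2$ of $n$ points has at most $n/E$ points on any curve of degree $E$, then $S$ determines at least
\[\left(1-\frac{C_0}{d^2}\right)\binom{n}{D}\]
ordinary curves of degree $d$.
\end{theorem}

No set determines more than $\binom{n}{D}$ ordinary curves, so in high degree almost every choice of $D$ points works.
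We should be clear about the limits of these theorems.
The values of $C_0$ and $d_0$ that come out of the proof are enormous, and we do not compute $E$ or $n_0(d)$.
We do not settle the complex conjecture for small degrees or for small sets.

To prove Theorem \ref{thm:proportion}, we follow \cite{BVZ} in projecting the Veronese surface from the span of a subset $B\subset S$.
Earlier proofs project onto a plane, where ordinary curves correspond to ordinary lines.
We stop one step sooner, in $\PP^3$.
The image is then a surface $Y$ that depends on the order of $N$ parameters, and non-ordinary curves give coplanar quadruples on $Y$.
Suppose that a fraction $\gamma$ of the spanned planes contain such a quadruple.
We first find a subconfiguration of \emph{bounded size} whose density of quadruples is still $\Omega(\gamma)$.
By a rank bound of Dvir, Garg, Oliveira, and Solymosi \cite{DGOS}, it has only $O(1/\gamma)$ degrees of freedom.
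On the other hand, because its size is bounded and $S$ is not concentrated on curves, such a subconfiguration must exist for a generic $B$, and it determines $Y$.
Hence $N=O(1/\gamma)$.

That dense real arrangements have dense pieces of bounded size is an idea of Solymosi \cite{So}, who used space partitions.
We need a complex version that loses only a constant factor.
We obtain it from the isotropic position of Barthe \cite{Ba} and Forster \cite{Fo}, together with Lelong's lower bound for the volume of an analytic set.
To deduce Theorem \ref{thm:main} we must also treat sets with many points on a curve, and for those we use the Elekes-Szab\'o theorem on collinear triples \cite{ES,RSZ}.

We expect that for every $d\geq 2$, the term $C_0/d^2$ in Theorem \ref{thm:proportion} can be replaced by one that tends to zero as $E\to\infty$.
Our argument cannot show this, because it has only $O(d^2)$ parameters to play against rigidity.

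\section{Coplanar quadruples}\label{sec:quadruples}

Let $Q\subset \PP^3$ be finite and let $k$ be a positive integer.
A \emph{$k$-system} on $Q$ is a family of four-point subsets of $Q$, called \emph{edges}, each with a weight from $\{1,\frac12,\dots,\frac1k\}$, such that
\begin{enumerate}
\item[(i)] every edge is coplanar, has no three points collinear, and spans a plane with at most $k$ points of $Q$;
\item[(ii)] the edges containing any three given points have total weight at most $1$.
\end{enumerate}
We write $w(\mathcal F)$ for the total weight of a set $\mathcal F$ of edges.
The \emph{valence} of a point is the total weight of the edges containing it, and the system is \emph{$\beta$-dense} if every point has valence at least $\beta|Q|^2$.
In this section we show that heavy systems have small dense subsystems, and that dense systems are nearly rigid.
It is essential that the next two lemmas do not depend on the ambient dimension $h$.

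\begin{lemma}\label{lem:cover}
Let $Y\subset\PP^{h-1}$ be an irreducible variety of dimension $j$ and degree $\delta$.
Any finite family of unit vectors in $\C^h$ that represent points of $Y$ can be partitioned into at most $9^{2j+2}\delta$ classes of diameter at most $1/2$.
\end{lemma}
\begin{proof}
Let $\widehat Y\subset\C^h$ be the cone over $Y$, and let $\omega$ be the volume of the unit ball of $\C^{j+1}$.
The part of $\widehat Y$ in the ball of radius $\rho$ around the origin has $(2j+2)$-dimensional volume $\delta\omega\rho^{2j+2}$.
By Lelong's inequality, the part in a ball of radius $\rho$ around any point of $\widehat Y$ has volume at least $\omega\rho^{2j+2}$ (for both facts see \cite[Section 15]{Ch}).
Take a maximal subfamily with mutual distances at least $1/4$.
The open balls of radius $1/8$ around its members are disjoint and lie within distance $9/8$ of the origin, so it has at most $9^{2j+2}\delta$ members.
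Assign each vector to a nearest member.
\end{proof}

The following is a variant of the theorems in \cite{Ba,Fo}.

\begin{lemma}\label{lem:forster}
Let $v_1,\dots,v_s\in\C^h$ have weights $w_i>0$.
Suppose that $\sum_{i\in J}w_i<\lambda\dim\operatorname{span}\{v_i:i\in J\}$ for every non-empty $J$.
Then there is an invertible matrix $A$ such that the vectors $u_i=Av_i/\|Av_i\|$ satisfy $\sum_i w_i|\langle u_i,u\rangle|^2\le\lambda$ for every unit vector $u$.
\end{lemma}
\begin{proof}
For $t\in\mathbb R^s$ put
\[M(t)=I+\sum_i e^{t_i}v_iv_i^*,\qquad \Phi(t)=\log\det M(t)-\frac1\lambda\sum_i w_it_i.\]
By the Cauchy-Binet formula, $\det M(t)=\sum_J a_J\exp(\sum_{i\in J}t_i)$, where $J$ runs over the index sets of linearly independent subfamilies and each $a_J$ is positive.
By Edmonds's description of the matroid polytope \cite{Ed}, the hypothesis says that $(w_i/\lambda)_i$ is an interior point of the convex hull of the indicator vectors of these sets.
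Hence $\Phi(t)\to\infty$ as $\|t\|\to\infty$, and $\Phi$ has a minimum.
There we have $e^{t_i}v_i^*M^{-1}v_i=w_i/\lambda$ for all $i$.
With $A=M^{-1/2}$ this gives $\sum_i w_iu_iu_i^*=\lambda A(M-I)A=\lambda(I-M^{-1})$, which is at most $\lambda I$.
\end{proof}

\begin{proposition}\label{prop:local}
There is an absolute constant $C_1\geq 1$ such that for all $\gamma>0$, $k$, and $m_0$, there is an $M$ with the following property.
If $n\ge M$, and a set $Q$ of at most $n$ points carries a $k$-system of weight at least $\gamma n^3$,
then some of the edges form a $(\gamma/C_1)$-dense $k$-system on a subset of $m$ points, with $m_0\le m\le M$.
\end{proposition}
\begin{proof}
Let $K\ge 6k/\gamma$ be large in terms of $\gamma$ and $m_0$.
Set $c_1=1536\cdot 9^6$, $c_2=4\cdot 9^8$, $M=c_1K$, and $R=\lfloor n/K\rfloor$.
Let $W\ge\gamma n^3$ be the total weight.
In the dual space, a point $q\in Q$ becomes a plane $q^*$, and the plane of an edge $e$ becomes a point $p_e$, which lies on at most $k$ of the planes $q^*$.

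\medskip\noindent{\bf Step 1:} \emph{The edges with $p_e$ on a given surface $\Sigma$ of degree $R$ have weight at most $W/2$.}\\
By (ii), their weight is at most the number of triples $(q_1,q_2,q_3)$ contained in one of them.
At most $Rn^2$ triples have $q_1^*\subset\Sigma$.
Any other plane $q_1^*$ contains at most $R$ lines of $\Sigma$, and a line through a point $p_e$ lies in at most $k$ of the planes.
So at most $kRn^2$ further triples have $q_1^*\cap q_2^*\subset\Sigma$.
For the remaining pairs $q_1,q_2$ there are at most $R$ choices for $p_e$, and then at most $k$ for $q_3$.
The total is at most $3kRn^2\le W/2$.

\medskip\noindent{\bf Step 2:} \emph{Choosing a metric.}\\
Let $h=\binom{R+3}{3}$, and let $v_e\in\C^h$ represent the image of $p_e$ under the Veronese embedding of degree $R$.
Put $\lambda=2W/h$, and choose a maximal set $\mathcal F$ of edges with $w(\mathcal F)\ge\lambda\dim\operatorname{span}\{v_e:e\in\mathcal F\}$; the empty set has this property.
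The span has dimension at most $h/2$, so the points $p_e$ with $e\in \mathcal F$ lie on a surface of degree $R$, and $w(\mathcal F)\le W/2$.
We discard $\mathcal F$.
By maximality, the remaining edges satisfy the hypothesis of Lemma \ref{lem:forster}, which gives unit vectors $u_e$.
Unit vectors at distance at most $1$ have an inner product of modulus at least $1/2$.
So for every unit vector $u$,
\begin{equation}\label{eq:ball}
w\big(\{e:\|u_e-u\|\le 1\}\big)\le 4\lambda\le 48W/R^3.
\end{equation}

\medskip\noindent{\bf Step 3:} \emph{Choosing a cell.}\\
The vectors $u_e$ represent points of a threefold of degree $R^3$.
Those with $q\in e$ represent points of a surface of degree $R^2$, the image of $q^*$.
For each $q$ we use Lemma \ref{lem:cover} to partition the edges containing $q$ into at most $9^6R^2$ classes of diameter at most $1/2$, which we call $q$-classes.
Call such a class \emph{light} if its weight is below $\tau=W/(4\cdot 9^6nR^2)$.
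The light classes have total weight at most $W/4$, so the edges that are in no light class have weight at least $W/4$.
By Lemma \ref{lem:cover} again, some set $\mathcal G$ of these edges has diameter at most $1/2$ and
\[w(\mathcal G)\ge \frac{W}{4\cdot 9^8R^3}\ge\frac{\gamma K^3}{c_2}.\]

Let $Q'$ be the union of the edges in $\mathcal G$, and fix $e_0\in\mathcal G$.
For every $q\in Q'$, some $q$-class meets $\mathcal G$.
It has weight at least $\tau$, and its vectors are within distance $1$ of $u_{e_0}$.
An edge lies in only four classes, one for each of its points, so \eqref{eq:ball} gives $|Q'|\tau\le 192W/R^3$.
Thus $|Q'|\le 768\cdot 9^6n/R\le c_1K$.

Finally, as long as some point of $Q'$ has valence below $\gamma K^2/(2c_1c_2)$ in $\mathcal G$, we delete it with its edges.
This removes at most half of the weight.
We are left with $m\le c_1K$ points, each of valence at least $\gamma K^2/(2c_1c_2)\ge\gamma m^2/(2c_1^3c_2)$.
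By (ii) no valence exceeds $m^2$, so $m\ge m_0$ if $K$ is large enough.
\end{proof}

We next state the rank bound of \cite[Theorem 1.3]{DGOS}, for blocks of size $1\times 3$ and four blocks per row.
A multiset of $\kappa$ linear forms on $\C^3$ is \emph{well-spread} if, for every subspace $U$, at least $\kappa\dim(U)/3$ of them do not vanish on $U$.

\begin{theorem}[Dvir-Garg-Oliveira-Solymosi]\label{thm:dgos}
Consider a matrix with $m$ columns whose entries are linear forms on $\C^3$, as a linear map on $\C^{3m}$.
Suppose that each row has at most four nonzero entries, that each column contains $\kappa$ entries that are well-spread, and that any two columns are simultaneously nonzero in at most $t$ rows.
Then the kernel has dimension at most $3m/(1+\kappa/(9t))$.
\end{theorem}

The authors of \cite{DGOS} used this to bound the degrees of freedom of systems of collinear triples.
We do the same for quadruples.

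\begin{proposition}\label{prop:rigid}
If a set $Q\subset\C^3$ of $m\ge 3k^2/\beta$ points carries a $\beta$-dense $k$-system, then the field $F$ generated by the coordinates of its points has transcendence degree at most $27/\beta$ over $\Q$.
\end{proposition}
\begin{proof}
An edge $\{q_1,\dots,q_4\}$ satisfies a relation $\sum a_iq_i=0$ with $\sum a_i=0$ and all $a_i\in F$ nonzero.
Let $\nu$ be a nonzero linear form over $F$ that is constant on its plane.
For any derivation $\partial$ of $F$, the vector $\sum a_i\partial q_i=-\sum(\partial a_i)q_i$ is parallel to the plane, so $\sum a_i\nu(\partial q_i)=0$.
Form the matrix with a column for each point, and with $k!\,w(e)$ copies of the row $(a_i\nu)_i$ for each edge $e$.
The derivations of $F$ embed in its kernel, so it suffices to bound the dimension of the kernel.

Each column has at least $\kappa=\lceil k!\,\beta m^2\rceil$ nonzero entries, and by (ii) we can take $t=k!\,m$.
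Let $\ell$ be a line through $q\in Q$, and consider an edge through $q$ whose plane contains $\ell$.
It has a point off $\ell$, and that point determines the plane.
So there are at most $mk^2$ such edges, and they give at most $k!\,mk^2\le\kappa/3$ rows.
Hence any $\kappa$ nonzero entries of a column are well-spread, and Theorem \ref{thm:dgos} gives the bound $27mt/\kappa\le 27/\beta$.
\end{proof}

\section{Hyperplanes spanned by points on a curve}\label{sec:sections}

In this section $\Gamma\subset\PP^r$ is a reduced curve with $r\ge 2$, and $A\subset\Gamma$ is a set of at most $n$ points.
Implied constants depend on $r$ and $\deg\Gamma$.
Curves of bounded degree form finitely many algebraic families, so an exceptional set that is defined by an algebraic condition on such a curve, and is not Zariski dense, lies in a hypersurface of bounded degree.
We use this without further comment.

A \emph{subcurve} of $\Gamma$ is a non-empty union of components, and a \emph{circuit} is a minimal linearly dependent set of points.
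We call a hyperplane \emph{admissible} if it is spanned by points of $A$ and contains no component of $\Gamma$.
Such a hyperplane contains only $O(1)$ points of $\Gamma$.

\begin{lemma}\label{lem:basic}
$(a)$ A hypersurface of bounded degree in the dual space contains $O(n^{r-1})$ admissible hyperplanes.
In particular, any given point lies on $O(n^{r-1})$ admissible hyperplanes.

$(b)$ Assign an integer $n_i\geq 0$ to each component $\Gamma_i$, with $\sum n_i=r$.
Suppose that for every subcurve, the sum of its $n_i$ is at most the dimension of its projective span.
Then all but $O(n^{r-1})$ of the ways to choose $n_i$ points of $A$ on each $\Gamma_i$ give a basis of an admissible hyperplane.
\end{lemma}
\begin{proof}
A form of bounded degree that does not vanish identically on a product of $r$ components has $O(n^{r-1})$ zeros in $A^r$ on that product.
For $(a)$, take a basis in $A^r$ of an admissible hyperplane, and a product of components that contains it.
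The rational map from this product to the dual space has a finite fibre at the basis, so it is dominant, and the equation of the hypersurface pulls back to such a form.
For $(b)$, Rado's theorem \cite{Ra} gives, for each $j$, an independent set consisting of $n_i$ points on each $\Gamma_i$ and one more point $p_j\in\Gamma_j$.
Now use the forms $\det(x_1,\dots,x_r,p_j)$.
\end{proof}

We need the following consequence of \cite[Theorem 6.1]{RSZ}, which strengthens a result of Elekes and Szab\'o \cite{ES}.

\begin{theorem}[Raz-Sharir-De Zeeuw]\label{thm:rsz}
Let $\Gamma_1,\Gamma_2,\Gamma_3\subset\PP^2$ be irreducible curves of bounded degree, not necessarily distinct, whose union has degree at least four.
Let $A_i\subset\Gamma_i$ have at most $n$ points.
Then $O(n^{11/6})$ triples of distinct points in $A_1\times A_2\times A_3$ lie on a line other than $\Gamma_1,\Gamma_2,\Gamma_3$.
\end{theorem}

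For $J\subset\Gamma$, let $\deg(J)$ be the total degree of the components that meet $J$.
The next proposition says that a circuit can occur often only if it is a complete hyperplane section of a subcurve.

\begin{proposition}\label{prop:circuits}
The number of admissible hyperplanes that contain a circuit $J\subset A$ with $|J|<\deg(J)$ is $O(n^{r-1/6})$.
\end{proposition}
\begin{proof}
We first recall a form of the uniform position principle.
Every hyperplane $H$ outside some hypersurface of the dual space meets $\Gamma$ transversally, and exchanging two points of $H\cap\Gamma$ on the same component takes circuits to circuits.
Indeed, over a suitable Zariski open set, the sections $H\cap\Gamma$ form a covering space whose monodromy preserves linear dependence.
As in \cite[Section III.1]{ACGH}, the monodromy is doubly transitive on the points of each component of degree at least two, and a small loop around a general point of the dual variety of that component transposes two of them.
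Different components have different dual varieties, so this loop fixes all other points of $H\cap\Gamma$.
Conjugating it gives the required transpositions.
By Lemma \ref{lem:basic}$(a)$, we only have to count hyperplanes $H$ with this property.

Extend $J$ to a set $I\subset A\cap H$ of $r+1$ points that spans $H$, so that $J$ is the only circuit in $I$.
Since $|J|<\deg(J)$, there are points $y\in J$ and $z\in(H\cap\Gamma)\setminus J$ on the same component.
Then $J'=(J\setminus\{y\})\cup\{z\}$ is also a circuit, which implies $z\notin I$.
The linear dependencies among $I\cup\{z\}$ are spanned by a dependency $\alpha$ with support $J$ and a dependency $\alpha'$ with support $J'$.
These are not proportional on $J\setminus\{y\}$, since the distinct points $y,z$ are independent.
So we can choose $x,x'\in J\setminus\{y\}$ with $\alpha'_x/\alpha_x\ne\alpha'_{x'}/\alpha_{x'}$.
Then no nonzero dependency vanishes at two of $x,x',y,z$.
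In other words, $B=I\setminus\{x,x',y\}$ is independent together with any two of these four points.

Project from the span of $B$ onto $\PP^2$.
The hyperplane $H$ becomes a line, on which $x,x',y,z$ have distinct images.
The components through $x,x',y$ are mapped to curves different from this line, because $H$ is admissible.
Their union meets the line in at least four points, so it has degree at least four.
The projection has fibres of bounded size on these components.
So by Theorem \ref{thm:rsz}, each of the at most $n^{r-2}$ sets $B$ occurs with $O(n^{11/6})$ triples $x,x',y$.
These data determine $H$.
\end{proof}

\section{Curves and the Veronese map}\label{sec:veronese}

Let $V:\PP^2\to\PP^D$ be the Veronese embedding of degree $d$, under which curves of degree $d$ correspond to hyperplanes.
A finite set $T\subset\PP^2$ is \emph{independent in degree $t$} if it imposes independent conditions on forms of degree $t$.
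When no degree is mentioned we mean $t=d$, so that independence and circuits refer to $V(T)$.
We write $T+x$ for $T\cup\{x\}$.

For an independent set $T$, composing $V$ with the projection from the span of $V(T)$ gives a rational map
\[\varphi_T:\PP^2\dashrightarrow\PP^{D-|T|}.\]
This is the hyperprojection of \cite{BVZ}.
Its hyperplanes correspond to the curves of degree $d$ through $T$, and it is undefined at the common points of these curves, the \emph{base points} of $T$.
We call $T$ \emph{closed} if it is independent and has no base points outside $T$.
Subsets of closed sets are closed.

\begin{lemma}\label{lem:independent}
$(a)$ If $T$ is independent in degree $t$, then $T+x$ is independent in degree $t+1$.

$(b)$ Let $\Gamma$ be a reduced curve of degree $e\le d$, and let $T$ be disjoint from $\Gamma$ and independent in degree $d-e$.
Then $\varphi_T$ agrees on $\Gamma$ with $V$, up to a linear isomorphism of the spans, and these spans have dimension $de-\binom{e-1}{2}$.

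$(c)$ A set of at most $2d+1$ points is independent, unless $d+2$ of them are collinear.
\end{lemma}
\begin{proof}
For $(a)$, multiply forms of degree $t$ by a linear form that vanishes at $x$ and at no other point of $T$.
For $(b)$, the multiples of the equation of $\Gamma$ take arbitrary values on $T$, so the spans of $V(T)$ and $V(\Gamma)$ are disjoint.
The latter has dimension $D-\binom{d-e+2}{2}=de-\binom{e-1}{2}$.
Part $(c)$ is in \cite[Proposition 1]{EGH}.
\end{proof}

A tuple of points is \emph{generic} if its affine coordinates are algebraically independent over $\Q$.
A constructible condition over $\Q$ holds for generic tuples if and only if it holds outside some hypersurface.

\begin{lemma}\label{lem:generic}
Let $d\geq 21$.

$(a)$ A generic set of $N-3$ points is closed, and two curves of degree $d$ through it meet transversally at each of its points.

$(b)$ Let $|B|=N-4$ and let $B+x$ be generic.
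Then $\varphi_B$ is injective on a Zariski open set containing $x$, and it maps every irreducible curve through $x$ birationally onto a curve of degree at least five.
\end{lemma}
\begin{proof}
Two general curves of degree $d$ meet transversally in $d^2$ points.
Any $N-2$ of these are independent, by the general position theorem \cite[Section III.1]{ACGH} applied to the Veronese image of the first curve.
So any $N-3$ of them satisfy $(a)$.
The pairs consisting of an independent $(N-3)$-tuple and a pencil through it form an irreducible variety, which dominates both the space of tuples and the space of pencils.
Hence $(a)$ holds for generic tuples.

We have $\varphi_B(x')=\varphi_B(x)$ only if $x'$ is a base point of $B+x$, so $(a)$ gives the open set in $(b)$.
Let $\Gamma$ be an irreducible curve through $x$, of degree $e$ and with multiplicity $m_b$ at $b\in B$.
It meets the open set, so it is mapped birationally, and by $(a)$ its image has degree $de-\sum m_b$.
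Since $x$ is generic over $\Q(B)$, the curve $\Gamma$ is not defined over the algebraic closure of that field.
So an automorphism of $\C$ takes $\Gamma$ to a different curve with the same degree and the same multiplicities at $B$.
B\'ezout's theorem gives $\sum m_b^2\le e^2$.
By the Cauchy-Schwarz inequality, $de-\sum m_b\ge e(d-\sqrt N)\ge 5$.
\end{proof}

\begin{lemma}\label{lem:sz}
Suppose that a set $S$ of at most $n$ points has at most $\varepsilon n$ points on any curve of degree $E$.
Then a hypersurface in $(\PP^2)^j$, of degree at most $E$ in each factor, contains at most $j\varepsilon n^j$ points of $S^j$.
\end{lemma}
\begin{proof}
Regard the equation as a form in the last point, and apply induction to one of its nonzero coefficients.
Where that coefficient does not vanish, the last point is confined to a curve of degree at most $E$.
\end{proof}

\section{The proportion of ordinary curves}\label{sec:proportion}

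In this section we prove Theorem \ref{thm:proportion}.
We assume $d\ge 21$.
Call a $D$-tuple of distinct points \emph{regular} if it is independent, the curve of degree $d$ through it is irreducible, and any $N-3$ of its points form a closed set.
By Lemma \ref{lem:generic}, all tuples outside some hypersurface are regular.
We first dispose of curves with very many points.

\begin{lemma}\label{lem:rich}
There is a $k=k(d)$ such that, if $E$ is large enough and $S$ is as in Theorem \ref{thm:proportion}, then at most $n^D/N$ regular tuples in $S^D$ lie on a curve of degree $d$ with more than $k$ points of $S$.
\end{lemma}
\begin{proof}
Fix the first $N-3$ points $B$ of the tuple, and let $P=\varphi_B(S\setminus B)\subset\PP^2$.
The curve $C$ through the tuple is the preimage of a line $\ell$.
As $C$ is irreducible, each point of $\ell$ has at most $d^2$ preimages.
So if $C$ has more than $k$ points of $S$, then $\ell$ has between $(k-N)/d^2$ and $n/E$ points of $P$.
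By the complex Szemer\'edi-Trotter theorem \cite{To,Za}, $O(n^2/j^3+n/j)$ lines contain at least $j\geq 2$ points of $P$.
Summing dyadically, our lines contain $O(d^2n^2/(k-N)+n^2/E)$ pairs of points of $P$.
Each pair comes from at most $d^4$ pairs in $S$, so it suffices to take $k$ and $E$ large.
\end{proof}

The following proposition is where rigidity meets the parameters of $B$.

\begin{proposition}\label{prop:nogeneric}
Let $k$ and $\beta>0$ be given, with $27/\beta<N-9$.
There is an $m_0$ such that for each $m\ge m_0$, some hypersurface $Z_m\subset(\PP^2)^D$ has the following property.
Let $B$ be an independent $(N-4)$-tuple, let $X$ be a set of $m$ points on which $\varphi_B$ is defined and injective, and suppose that $\varphi_B(X)$ carries a $\beta$-dense $k$-system.
Then $(B,x_1,x_2,x_3)\in Z_m$ for some distinct $x_1,x_2,x_3\in X$ whose images lie in a common edge.
\end{proposition}
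\begin{proof}
There are finitely many abstract weighted systems on $m$ points.
The pairs $(B,X)$ that realize one of them form a constructible set over $\Q$, which we split into finitely many irreducible locally closed pieces over $\overline\Q$.
It suffices to show that on each piece, one of the maps $(B,X)\mapsto(B,x_1,x_2,x_3)$ is not dominant.
Suppose that they are all dominant, and let $(B,X)$ be a generic point of the piece.
Then $(B,x_1,x_2,x_3)$ is generic for every triple in an edge.
In particular, $B+x$ is generic for every $x\in X$.

Let $Q=\varphi_B(X)$, and let $Y\subset\PP^3$ be the closure of the image of $\varphi_B$.
By Lemma \ref{lem:generic}, $Y$ is an irreducible surface, and its degree is at most $d^2$.
We claim that no other surface of the same degree contains $Q$.
Otherwise, pulling back its equation shows that $X$ lies on a plane curve of degree at most $d^3$.
Let $\Gamma\supset Q$ be the union of the images of those components that meet $X$.
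Then $\deg\Gamma\le d^4$, and by Lemma \ref{lem:generic}$(b)$ every component of $\Gamma$ has degree at least five.
At most $d^4$ planes contain a component of $\Gamma$.
An edge is a circuit of four points, so by Proposition \ref{prop:circuits} the edges span only $O_d(m^{17/6})$ other planes.
Each plane contains at most $k^4$ edges, while there are at least $\beta m^3/4$ edges.
This is impossible for large $m$, which proves the claim.

Choose affine coordinates with $Q\subset\C^3$, and let $F$ be the field generated by the coordinates of the points of $Q$.
By the claim, $Y$ is defined over $F$.
So is the plane of any edge, and therefore every component of the intersection of this plane with $Y$ is defined over $\overline F$.
Let $C$ be the curve of degree $d$ through $B$ and three points of the edge.
These $D$ points are generic, so $C$ is smooth, and the ratios of its coefficients have transcendence degree $D$.
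By Lemma \ref{lem:generic}$(b)$, $C$ is birational to one of the components just mentioned, so it is isomorphic to a smooth curve defined over $\overline F$.
The line bundle $\mathcal O_C(1)$ is one of the finitely many $(d-3)$rd roots of the canonical bundle, so it is also defined over $\overline F$, and its complete linear system embeds $C$ in $\PP^2$.
Thus $C$ is the image of a plane curve defined over $\overline F$ under a projective transformation.
Such a transformation involves eight parameters, so $F$ has transcendence degree at least $D-8=N-9$.
For $m\ge 3k^2/\beta$ this contradicts Proposition \ref{prop:rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proportion}]
Let $\varepsilon=5400\,C_1/N$.
We show that at most $\varepsilon n^D$ tuples in $S^D$ fail to be the list of the points of $S$ on an ordinary curve.
Since $N\ge d^2/2$, this proves the theorem.
We may assume $\varepsilon<1$, so $d\ge 21$.

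Put $\gamma=\varepsilon/100$ and $\beta=\gamma/C_1$, so that $27/\beta=N/2<N-9$.
Take $k$ from Lemma \ref{lem:rich}, then $m_0$ from Proposition \ref{prop:nogeneric}, and then $M$ from Proposition \ref{prop:local}.
Let $Z\subset(\PP^2)^D$ be a hypersurface that contains all irregular tuples, and all $Z_m$ with $m_0\le m\le M$.
These choices depend only on $d$.
Choose $E\ge M$ so large that Lemma \ref{lem:rich} applies and, by Lemma \ref{lem:sz}, at most $n^D/N$ tuples of $S^D$ lie in $Z$.
Note that $n\ge E$.

Suppose that more than $\varepsilon n^D$ tuples fail.
Then at least $(\varepsilon-2/N)n^D$ regular tuples lie on a curve $C$ of degree $d$ with $D<|C\cap S|\le k$.
For each such tuple and each further point $y\in C\cap S$, give the pair (tuple, $y$) the weight $1/(|C\cap S|-D)$.
The total weight is at least $(\varepsilon-2/N)n^D$.
The tuple together with $y$ contains a unique circuit, which includes $y$.
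It misses at most one point of the tuple, because $y$ is not a base point of any $N-3$ of them.
By symmetry, at least a fraction $1-3/D\ge 1/2$ of the weight comes from pairs for which the circuit includes the last three points of the tuple.

Write such a tuple as $(B,x_1,x_2,x_3)$, and call $\{x_1,x_2,x_3,y\}$ an edge of $B$, with the same weight $1/(|C\cap S|-D)$.
Its image under $\varphi_B$ is coplanar with no three points collinear.
Any three of its points determine $C$ together with $B$, so the edges of $B$ through three given points have weight at most $1$.
Now delete every edge that has three points forming a tuple in $Z$ with $B$.
Each edge of $B$ arose from at most $24$ pairs, so the remaining weight, summed over all $B$, is at least
\[\frac{1}{48}\left(\varepsilon-\frac2N\right)n^D-\frac{n^D}{N}\ \ge\ \gamma n^D.\]
Hence some $B\in S^{D-3}$ has edges of total weight at least $\gamma n^3$.
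For every point $x$ in one of these edges, the set $B+x$ is closed, so $\varphi_B$ is injective on these points.
The images of the edges therefore form a $k$-system.
Proposition \ref{prop:local} gives a $\beta$-dense subsystem on $m$ points, with $m_0\le m\le M$.
By Proposition \ref{prop:nogeneric}, one of its edges should have been deleted, which is a contradiction.
\end{proof}

\section{The number of ordinary curves}\label{sec:number}

We now prove Theorem \ref{thm:main}.
Fix $d\geq 21$, and consider a sequence of sets $S$ with $n=|S|\to\infty$, none of them contained in a curve of degree $d$.
Asymptotic notation refers to this sequence, and implied constants may depend on it.
It is enough to prove the theorem along a subsequence of any such sequence.
A reduced curve $\Gamma$ of fixed degree, varying with $S$, is \emph{heavy} if each of its components contains $\Omega(n)$ points of $S$.
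A subset of $S$ is \emph{diffuse} if, for every fixed $E$, it has $o(n)$ points on any curve of degree $E$.

Let $\Gamma$ be a heavy curve of degree $e$, with components $\Gamma_i$ of degrees $e_i$, such that every subcurve other than $\Gamma$ has degree at most three.
If $e\le d$, then $S\setminus\Gamma$ is not contained in a curve of degree $d-e$.
So it has a subset of $\binom{d-e+2}{2}$ points that is independent in degree $d-e$, which we call a \emph{complement} of $\Gamma$; such sets are also used in \cite{Hu}.
If $e>d$, the complement is the empty set.
Let $T$ be a complement if $e\ne 3$.
If $e=3$, let $T$ be a complement together with one more point of $S\setminus\Gamma$, assuming for now that there is one.
Put $r=D-|T|$.

We choose integers $g_i\ge 0$ with $\sum(de_i-g_i)=r$ as follows.
If $e\le 2$, all $g_i$ are zero.
If $e=3$, then $g_1=2$ and the others are zero.
If $e\ge 4$, we take $g_i=e_i$ for $i\ge 2$.
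In this last case $de-r$ equals $\binom{e-1}{2}$ or $de-D$, according as $e\le d$ or $e>d$.
Both are at least $e-1$, so $g_1\ge e_1-1$.
A reducible $\Gamma$ has $e\le 6$, so $g_i\le de_i$ in all cases.

A \emph{selection} is a set $I\subset S$ of smooth points of $\Gamma$, with $de_i-g_i$ points on each $\Gamma_i$.
There are $\Theta(n^r)$ selections.
A subcurve of degree $e'$ contains at most $de'$ points of $I$, at most $de'-2$ if $e'\ge 3$, and at most $de'-e'+1$ if $e\ge 4$.
The error terms in the next two lemmas are uniform in $T$.

\begin{lemma}\label{lem:selection}
For all but $O(n^{r-1/6})$ selections $I$, the set $T\cup I$ lies on a unique curve $C_I$ of degree $d$, and $C_I$ contains no component of $\Gamma$ and no point of $(S\cap\Gamma)\setminus I$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:independent}, $\varphi_T$ is defined and injective on $\Gamma$, and the image spans $\PP^r$.
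Thus each $\Gamma_i$ is mapped to a curve of degree $de_i$.
On a subcurve of degree $e'\le 2$, the map is the Veronese embedding, with a span of dimension $de'$.
On a cubic subcurve other than $\Gamma$, the span has dimension $3d-1$.
So by Lemma \ref{lem:basic}$(b)$, all but $O(n^{r-1})$ selections are mapped to a basis of an admissible hyperplane, which corresponds to $C_I$.

Suppose that $C_I$ contains another point $y\in S\cap\Gamma$.
Then some $J\subset I+y$ is mapped to a circuit.
Let $e'$ be the total degree of the components that meet $J$.
If $e'\le 2$, then $J$ is itself dependent.
But by B\'ezout's theorem $J$ has at most $2d$ points and no $d+2$ on a line, which contradicts Lemma \ref{lem:independent}$(c)$.
So $e'\ge 3$ and $|J|\le de'-1$, and Proposition \ref{prop:circuits} applies.
\end{proof}

\begin{lemma}\label{lem:four}
If $e\ge 4$, then $C_I$ is ordinary for all but $O(n^{r-1/6})$ selections $I$.
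\end{lemma}
\begin{proof}
Fix $y\in S\setminus(\Gamma\cup T)$, and consider the selections from Lemma \ref{lem:selection} with $y\in C_I$.
The set $T+y$ is independent in degree $d-3$.
So $\varphi_{T+y}:\PP^2\dashrightarrow\PP^{r-1}$ is defined and injective on $\Gamma$, and it maps $\Gamma_i$ to a curve of degree $de_i$.
It maps $I$ to $r$ points that span an admissible hyperplane, so some $J\subset I$ is mapped to a circuit.
Let $e'$ be the total degree of the components that meet $J$, so that $|J|\le de'-e'+1$.
If $e'=1$, then $|J|\leq d$, and the image of $J$ is independent by Lemma \ref{lem:independent}$(b)$ and $(c)$.
Therefore $e'\geq 2$ and $|J|<de'$.
By Proposition \ref{prop:circuits} there are $O(n^{r-1-1/6})$ such selections, and we sum over $y$.
\end{proof}

The next lemma covers the case in which no extra point was available for $e=3$.
Here almost all of the curves may fail to be ordinary, as in the elliptic curve construction of \cite{BVZ}.

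\begin{lemma}\label{lem:cubic}
If $\Gamma$ is a heavy cubic and $S\setminus\Gamma$ is a complement of $\Gamma$, then $S$ determines $\Omega(n^{3d-4})$ ordinary curves.
\end{lemma}
\begin{proof}
The forms of degree $d$ that vanish on $S\setminus\Gamma$ restrict isomorphically to the sections of $\mathcal O_\Gamma(d)$.
We use the group law on a reduced cubic, in the following standard form.
A line bundle of degree one on $\Gamma_1$, and degree zero on the other components, has a unique nonzero section up to scalars, and this section vanishes at a single smooth point of $\Gamma$.
This identifies the smooth points of $\Gamma$ on $\Gamma_1$ with the group $G=\operatorname{Pic}^0(\Gamma)$, which is an elliptic curve, $\C^*$, or $\C$.

Fix a set $U\subset S$ of $3d-4$ smooth points of $\Gamma$, with $de_1-4$ on $\Gamma_1$ and $de_i$ on every other $\Gamma_i$.
It suffices to find an ordinary curve through $U$.
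Let $A\subset G$ consist of the smooth points of $\Gamma$ in $(S\cap\Gamma_1)\setminus U$.
There is an element $\theta\in G$ such that, for distinct $a,b,x\in A$, a unique curve of degree $d$ passes through $S\setminus\Gamma$, $U$, and $a,b,x$, and its residual intersection with $\Gamma$ is the point
\[\sigma_{ab}(x)=\theta-a-b-x.\]
This curve is ordinary unless $\sigma_{ab}(x)\in A\setminus\{a,b,x\}$.

Suppose that none of these curves is ordinary, and fix distinct $a,b,c\in A$.
Each of the bijections $\sigma_{ab},\sigma_{bc},\sigma_{ca}$ maps all but at most two elements of $A$ into $A$.
So their composition $x\mapsto\theta-2a-x$ maps all but at most six elements of $A$ into $A$.
As $G$ has at most four elements of order dividing two, we can choose $x\in A$ such that $a$, $x$, and $y=\theta-2a-x$ are distinct elements of $A$.
But then $\sigma_{ax}(y)=a$, so the curve through $a,x,y$ is ordinary after all.
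\end{proof}

\begin{lemma}\label{lem:mixed}
Suppose that $\Gamma$ is a heavy irreducible curve of degree at most three, and that $S\setminus\Gamma$ has a diffuse subset $S'$ of $\Omega(n)$ points.
Then $S$ determines $\Omega(n^D)$ ordinary curves.
\end{lemma}
\begin{proof}
We consider tuples $(B,x_1,x_2,x_3)$ with $B\in (S')^{N-4}$ and $x_i\in S\cap\Gamma$.
Any four points of $\Gamma$ are independent.
So for $B$ outside a hypersurface, $B$ is closed and $\varphi_B(\Gamma)$ spans $\PP^3$.
By Lemma \ref{lem:sz}, this excludes only $o(n^{N-4})$ tuples $B$.
For each other $B$, all but $O(n^2)$ triples are mapped to a basis of an admissible plane.
It remains to show that, for all but $o(n^D)$ of these tuples, the corresponding curve has no further point $y\in S$.

Fix $y$.
Call $B$ \emph{good} if $B+y$ is closed and $\varphi_{B+y}$ maps $\Gamma$ birationally onto a plane curve of degree at least four.
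We claim that a general $B$ is good.
The first condition follows from Lemma \ref{lem:generic}$(a)$, since projective transformations act transitively on $y$.
For the second, take a general curve $C$ of degree $d$ through $y$, and a general tuple $B$ on $C$.
Then $B$ is a general tuple, and $C$ is a general member of the net through $B+y$.
The curve $C$ is irreducible and meets $\Gamma$ in at least four points besides $y$.
Any two of them are independent together with $y$, and they remain so when we add $B$, because $V(C)$ spans a hyperplane.
So $\varphi_{B+y}$ is injective on these points.
They form the preimage in $\Gamma$ of a general line, which proves the claim.

If $B$ is good and the curve of the tuple has $y$ as a further point, then $\varphi_{B+y}$ maps $x_1,x_2,x_3$ to collinear points.
The map fails to be injective at only $O(1)$ points of $\Gamma$, so by Theorem \ref{thm:rsz} there are $O(n^{11/6})$ such triples.
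By Lemma \ref{lem:sz}, only $o(n^{N-4})$ tuples $B$ are not good, uniformly in $y$.
For each of those we get $O(n^2)$ triples, by Lemma \ref{lem:basic}$(a)$ applied to the point $\varphi_B(y)$.
Summing over $B$ and $y$ gives $o(n^{N-1})=o(n^D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $d_0\ge 21$ with $C_0/d_0^2\le 1/2$.
Start with the empty curve $\Gamma$.
As long as $S\setminus\Gamma$ is not diffuse, we can pass to a subsequence and add a heavy irreducible curve to $\Gamma$.
We stop when $S\setminus \Gamma$ is diffuse or $\deg\Gamma\ge4$.
After passing to a further subsequence, we are in one of three cases.

\medskip\noindent{\bf Case 1:} \emph{There is a heavy curve of degree at least four.}\\
Let $\Gamma$ be a minimal such curve, of degree $e$.
By Lemma \ref{lem:four}, each complement $T$ lies on $\Omega(n^r)$ ordinary curves, with $r\ge 4d-3>d$.
This proves $(a)$.

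Under the hypothesis of $(b)$, there are $\Omega(n^{|T|})$ complements.
Indeed, while building a complement point by point, we can take a curve of degree $d-e$ through the points chosen so far, and then choose any of the at least $(1-c)n$ points outside this curve and $\Gamma$.
An ordinary curve contains $O(1)$ complements, so there are $\Omega(n^{|T|+r})=\Omega(n^D)$ ordinary curves.

\medskip\noindent{\bf Case 2:} \emph{$\deg\Gamma\le 3$, and $S\setminus\Gamma$ is a diffuse set of $\Omega(n)$ points.}\\
We get $\Omega(n^D)$ ordinary curves, from Theorem \ref{thm:proportion} if $\Gamma$ is empty, and otherwise from Lemma \ref{lem:mixed} applied to a component of $\Gamma$.

\medskip\noindent{\bf Case 3:} \emph{$\Gamma$ has degree $e\in\{1,2,3\}$, and $|S\setminus\Gamma|=o(n)$.}\\
This case does not occur in $(b)$.
If $e=3$ and $S\setminus\Gamma$ is a complement, then Lemma \ref{lem:cubic} proves $(a)$.
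Otherwise Lemma \ref{lem:selection} applies, with $r$ equal to $d$, $2d$, or $3d-2$.
The set $T$ is independent in degree $d-1$, so $\varphi_T$ is defined at every $y\in S\setminus(\Gamma\cup T)$.
By Lemma \ref{lem:basic}$(a)$, such a point lies on $O(n^{r-1})$ of the curves $C_I$.
There are only $o(n)$ such points, so all but $o(n^r)$ selections give an ordinary curve.
For $e=1$ the number of selections is $(1-o(1))\binom{n}{d}$, and for $e=2,3$ it has a larger order of magnitude.
\end{proof}

\section{Constructions with few ordinary curves}\label{sec:construction}

We finish by checking that both parts of Theorem \ref{thm:main} are best possible.
The first construction gives the bound in \cite[Theorem 1.6]{Hu}.

Let $T$ be a set of $\binom{d+1}{2}$ points that is not contained in a curve of degree $d-1$.
Let $S$ consist of $T$ and $n-|T|>D$ points on a line $\ell$ disjoint from $T$.
Then $S$ is not contained in a curve of degree $d$.
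An ordinary curve cannot contain $\ell$, so it has at most $d$ points on $\ell$.
Since $|T|+d=D$, it passes through all of $T$ and exactly $d$ points of $\ell$.
Hence $S$ determines at most $\binom{n-|T|}{d}=(1-o(1))\binom nd$ ordinary curves, matching part $(a)$.

Next let $S$ be any set with all but $\delta n$ of its points on a curve $C$ of degree $d$.
An ordinary curve other than $C$ is determined by its $D$ points, so one of them lies outside $C$.
Hence there are at most $1+\delta n^D$ ordinary curves, and the condition in part $(b)$ cannot be weakened to allow $c\to 1$.

\end{document}
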